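\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\eps}{\epsilon}
\newcommand{\muhat}{\hat\mu}
\newcommand{\Pb}{\bar\Phi}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{estimator}{Estimator}
\newtheorem{example}{Example}

\title{Exact Gaussian Accuracy for Mean Estimation in $\mathbb{R}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how accurately the mean of a real distribution can be estimated when its variance $\sigma^2$ is finite but unknown. On Gaussian data the sample mean has error $z\sigma/\sqrt n$ at confidence $1-\delta$, where $z$ is the two-sided normal quantile. For every $\delta$ below an absolute constant $\delta_0$, we give an estimator whose error on \emph{any} distribution is at most $(1+O(\frac{\log(n/\delta)}{n}))\,z\sigma/\sqrt n$. For fixed $\delta$, earlier guarantees stay a constant factor above this benchmark however large $n$ is. Some upper limit on $\delta$ is necessary, since the benchmark is unattainable at $\delta=\frac14$. A second estimator has an explicit guarantee for all $n$ and $\delta$. Together they show that the minimax error is $(1+o(1))\,\sigma\sqrt{e^{z^2/n}-1}$ as $n\to\infty$, uniformly over $e^{-n^{3/2}}\le\delta\le\delta_0$.
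\end{abstract}

\section{Introduction}

How much accuracy does one lose, in estimating a mean, by dropping the assumption that the data are Gaussian? Lee and Valiant~\cite{LV} showed that, assuming only a finite variance, the loss is a factor that tends to 1 when the failure probability $\delta$ and the ratio $\frac1n\log\frac1\delta$ both tend to 0. We remove both limits. The sharp constant is attained at each fixed small $\delta$, and we find the formula that replaces the Gaussian error when $\log\frac1\delta$ is comparable to $n$ or larger.

\subsection{The Model and Main Results}

We observe independent samples $x_1,\dots,x_n$ from a distribution $D$ on $\mathbb R$ with mean $\mu$ and finite variance $\sigma^2$. An estimator is a measurable function $\muhat$ of the samples, which may depend on $\delta$ but not on $D$. Call it \emph{$(\eps,\delta)$-accurate} if
\[
\Pr\big(|\muhat-\mu|>\eps\sigma\big)\le\delta\qquad\text{for every such }D.
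\]
Let $\eps^*(n,\delta)$ be the infimum of the $\eps$ for which such an estimator exists. Throughout, $\Pb$ is the standard normal upper tail, $z$ is defined by $2\Pb(z)=\delta$, and $L=\log\frac1\delta$.

Gaussian data force $\eps^*\ge z/\sqrt n$. The proof in~\cite{LV} gives
\[
\eps^*\le\Big(1+O\big(\tfrac{\log L}{L}+\sqrt{L/n}\big)\Big)\sqrt{2L/n}
\]
when $\delta$ and $L/n$ are small. Since $z^2=2L-\log L+O(1)$, a gap remains at every fixed $\delta$. Our main result closes it.

\begin{theorem}\label{thm:main}
There are absolute constants $\delta_0,C>0$ such that, if $\delta\le\delta_0$ and $n\ge CL$, then for every $D$ with finite variance, Estimator~\ref{est:main} satisfies
\[
|\muhat-\mu|\le\Big(1+C\,\frac{\log(n/\delta)}{n}\Big)\frac{z\sigma}{\sqrt n}
\]
with probability at least $1-\delta$. Consequently $\lim_{n\to\infty}\sqrt n\,\eps^*(n,\delta)=z$ for every $\delta\le\delta_0$.
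\end{theorem}

The central limit theorem does not give this, because its convergence is not uniform in $D$. For each $n$ the class contains distributions whose variance comes from a few rare values. The next result has no restriction on the parameters.

\begin{theorem}\label{thm:all}
For all $n\ge1$ and $\eps>0$, Estimator~\ref{est:all} satisfies, for every $D$ with finite variance,
\[
\Pr\big(|\muhat-\mu|>\eps\sigma\big)\le e\Big(1+\frac{n\eps^2}{1+\eps^2}\Big)(1+\eps^2)^{-n/2}.
\]
In particular $\eps^*(n,\delta)\le\sqrt{(8(L+3)/\delta)^{2/n}-1}$ for all $n\ge1$ and $\delta\in(0,1)$.
\end{theorem}

Combining the two with lower bounds determines the minimax error.

\begin{theorem}\label{thm:minimax}
As $n\to\infty$, uniformly over $e^{-n^{3/2}}\le\delta\le\delta_0$,
\[
\eps^*(n,\delta)=\Big(1+O\Big(\sqrt{\tfrac{\log n}{n}}\Big)\Big)\sqrt{e^{z^2/n}-1}.
\]
The lower bound holds even for randomized estimators that are told $\sigma$.
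\end{theorem}

One would like Theorem~\ref{thm:main} for every $\delta\in(0,1)$, but that statement is false. Proposition~\ref{prop:lower} gives $\sqrt n\,\eps^*(n,\delta)\ge\sqrt L$, and at $\delta=\frac14$ we have $\sqrt L>1.17$ while $z<1.16$. We do not determine the largest admissible $\delta_0$. The value that our proof provides is extremely small, and we have not computed it.

\subsection{Our Approach}

We start from the estimator of~\cite{LV}, which discards a fraction of each sample, proportional to its squared distance from a pilot estimate. We make two changes. The total discarded weight becomes $(z^2-1)/6$, in place of $L/3$. We also add a small \emph{dither} to the output, whose size is read from the gaps between samples. The dither is extracted from the order of the samples, so the estimator is deterministic.

\subsection{Motivation: Perturbing the Gaussian}

The following calculation explains the choice $(z^2-1)/6$. It is not used in the proofs.

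\begin{example}
Scale the data so that their sum is standard normal, with density $\phi$. Now introduce, with a small probability $p$, one jump of size $x$, keeping the mean and variance fixed. Suppose the estimator counts this jump as $x-\beta x^3$. To first order in $p$, the probability of exceeding $z$ changes by $p$ times
\[
\Pb(z-x+\beta x^3)-\Pb(z)-\phi(z)\Big(x+\frac{zx^2}2\Big)=\phi(z)\Big(\frac{z^2-1}{6}-\beta\Big)x^3+O(x^4).
\]
As $x$ can have either sign, we need $\beta=(z^2-1)/6$. The coefficient of $x^4$ is then $-\phi(z)z(3z^2-1)/24$, which is negative for large $z$. So small jumps make estimation easier, by an amount governed by their fourth moment.
\end{example}

There is a competing effect. If the data lie on a lattice of small span $h$, tail probabilities oscillate by an amount of order $h$, while the fourth-moment gain is only of order $h^2$. The dither removes the oscillation at a cost of order $h^2$, which the gain can pay for.

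\subsection{Key Contributions in Our Construction and Analysis}

Theorem~\ref{thm:main} allows no loss in the failure probability, even for distributions arbitrarily close to Gaussian. We measure non-Gaussianity by one number $\kappa$, a truncated fourth moment. We then show that the failure probability gains a factor $e^{-c\kappa}$, and that \emph{every} approximation error is small compared with $\kappa$.

When $\kappa$ is large, a Chernoff bound suffices. When $\kappa$ is small, we dominate the estimator by a sum of independent terms plus a quadratic remainder, and we evaluate the tail by tilting and Fourier inversion. The dither has a compactly supported characteristic function, so no smoothness of $D$ is needed.

Theorem~\ref{thm:all} has a separate short proof, based on a weighted norm of the polynomial whose roots are the samples.

\section{Related Work}

The median-of-means estimator~\cite{NY,JVV,AMS} has error $O(\sigma\sqrt{L/n})$. Catoni~\cite{Catoni} obtained the leading term $\sigma\sqrt{2L/n}$ when the variance is known or the kurtosis is bounded. Devroye et al.~\cite{DLLO} showed that, without such information, a sub-Gaussian estimator must depend on $\delta$. Lee and Valiant~\cite{LV} obtained Catoni's leading term from finite variance alone. Their work is the closest to ours: we use their weights, and Lemma~\ref{lem:quad} is a strict form of their key inequality.

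Degenne and Mathieu~\cite{DM} proved $\eps^*\le\sqrt{(2e(n+1)^2/\delta)^{2/n}-1}$, with a lower bound of the same shape that builds on Nishiyama~\cite{Nishiyama}. They note that their upper bound is near-optimal only for $\delta\ll1/n$. Theorem~\ref{thm:all} replaces their factor $2e(n+1)^2$ by one that is at most $e(n+1)$ and is also $O(1+L)$. For \emph{known} variance, van Parys and Zwart~\cite{vPZ} proved the bound $2(1+\eps^2)^{-n/2}$ and the optimality of its exponent. The proof of Theorem~\ref{thm:all} follows these papers in playing two quadratic test functions against each other. The polynomial norm in it is a weighted Bombieri norm~\cite{BBEM}.

Sharp constants and normal approximations for other robust estimators are studied by Minsker~\cite{Minsker}, by Oliveira, Orenstein and Rico~\cite{OOR}, and by Cai, Li and Xu~\cite{CLX}. We know of no earlier result attaining the normal quantile at fixed $\delta$ uniformly over all distributions of finite variance, even with $\sigma$ known.

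In $\mathbb R^d$, leading constants are studied in~\cite{LVhigh,GHP,Rubtsov}. Rubtsov~\cite{Rubtsov}, building on work of Lee, Mathashery, Valiant and Wang, attains the leading term $\sqrt{2L/n}$ for $d=o(L)$. At $d=1$ his remainder has the same order as that of~\cite{LV}. Gupta, Hopkins and Price~\cite{GHP} observed and exploited the fact that Catoni's bound has slack when outliers carry part of the variance. Our gain $e^{-c\kappa}$ is a quantitative form of this phenomenon.

Exponential tilting and band-limited smoothing go back to Cram\'er and Esseen; see~\cite{Petrov}. Randomizing to remove lattice effects is also classical~\cite{Stevens}. Our handling of the nonlinear remainder is in the spirit of Chen and Shao~\cite{CS}.

\section{Our Estimator}

Let $W^*$ be a random variable with density $\frac{3}{8\pi}\big(\frac{\sin(w/4)}{w/4}\big)^4$. It is symmetric, has variance 12, and its characteristic function vanishes outside $[-1,1]$. Write $\clip(s,t)=\max(-t,\min(s,t))$. Let $m=\lfloor n/6\rfloor$, and call the first $2m$ samples the \emph{head} and the others the \emph{tail}.

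\begin{estimator}\label{est:main}
Given $x_1,\dots,x_n$ and $\delta$, put $\beta=(z^2-1)/6$.
\begin{enumerate}
\item Let $x_0$ be the median-of-means estimate from the head, using $k$ groups of size $\lfloor 2m/k\rfloor$, where $k$ is the least odd integer with $k\ge8\log(n/\delta)$.
\item Let $A$ be the supremum of the $v>0$ with $\sum_{i=1}^n\min(v(x_i-x_0)^2,1)\le\beta$. If $A=\infty$, output $x_0$.
\item Among the gaps $|x_{2j}-x_{2j-1}|$, $j\le m$, let $H$ be the smallest such that the gaps of size at most $H$ carry at least half of the sum of the squared gaps.
\item Suppose the tail has $R_0$ distinct rearrangements, and the observed one is the $R$-th in lexicographic order. Let $W$ be the $(R-\frac12)/R_0$ quantile of $W^*$.
\item Output
\[
\muhat=x_0+\frac1n\sum_{i=1}^n(x_i-x_0)\big(1-\min(A(x_i-x_0)^2,1)\big)+\frac1n\clip\big(HW,A^{-1/2}\big).
\]
\end{enumerate}
\end{estimator}

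\subsection{Meaning of the Estimator}

Steps 1 and 2 and the sum in Step 5 are the Lee--Valiant estimator with a different budget. Step 3 finds the scale on which the data might look discrete. It gives a gap weight equal to its square, so that neither many tiny gaps nor a few outliers with little variance can determine $H$. Step 4 imitates a draw of $W^*$. If random bits are available, one may use an independent draw instead, and the proof only gets shorter.

\subsection{Structural Properties of the Estimator}

The estimator commutes with every map $x\mapsto sx+t$ with $s\ne0$, and it is exact when $\sigma=0$. It therefore suffices to take $\mu=0$ and $\sigma=1$, and to bound the probability of a large \emph{positive} error by $\Pb(z)$. Put
\[
N=z^2,\qquad \tau=z/\sqrt n,\qquad \gamma=\log(n/\delta)/n .
\]
Note that $\tau^2\le2\gamma$. The hypotheses of Theorem~\ref{thm:main} let us assume that $N$ is large and $\gamma$ is small. We write $c,C$ for positive absolute constants that may change from line to line. The notation $o(\cdot)$ refers to $N\to\infty$, uniformly in $n$ and $D$.

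By Chebyshev's and Hoeffding's inequalities, there is an absolute constant $C_0$ such that the event $\mathcal P=\{x_0^2\le C_0\gamma\}$ fails with probability at most $e^{-k/8}\le\delta/n$.

Let $\mathcal G$ be the $\sigma$-field generated by the head and the multiset of tail values. For any i.i.d.\ sample, $R$ is uniform given $\mathcal G$. Hence for every half-line $I$,
\begin{equation}\label{eq:rank}
\big|\Pr(W\in I\mid\mathcal G)-\Pr(W^*\in I)\big|\le1/R_0 .
\end{equation}
Moreover $R_0\ge2n/3$ unless the tail is constant.

\subsection{Representing the Estimator by Sums Centered at the Mean}

Rescale by setting $y_i=\tau x_i$, $b=\tau x_0$, $\alpha=A/\tau^2$ and $h=\tau H$. A generic sample $y$ has $\Exp y=0$ and $n\Exp y^2=N$. For $v>0$ define $\chi_v(y)=\min(vy^2,1)$ and $\psi_v(y)=y(1-\chi_v(y))$, with their pointwise limits at $v=\infty$. Let
\[
M_v=\sum_i\chi_v(y_i),\quad \Psi_v=\sum_i\psi_v(y_i),\quad
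M^b_v=\sum_i\chi_v(y_i-b),\quad \Psi^b_v=nb+\sum_i\psi_v(y_i-b).
\]
Then $n\tau\muhat=\Psi^b_\alpha+Z$, where $Z=\clip(hW,\alpha^{-1/2})$. Also $M^b_\alpha\le\beta$, with equality if $\alpha<\infty$. For a constant $C_1$, the event to be bounded is
\[
F=\mathcal P\cap\{\Psi^b_\alpha+Z>(1+C_1\gamma)N\}.
\]
The next lemma eliminates the pilot. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:center}
Let $\alpha_0=e^{-45}$ and $\alpha_1=(11/6)^2$. On $\mathcal P$, for all $v\le\alpha_1$,
\begin{equation}\label{eq:sqrt}
\Big|\sqrt{M_v}-\sqrt{M_v^b}\Big|\le C\sqrt{\gamma N}.
\end{equation}
If $C_1$ is a large enough constant and $\gamma$ is small enough, then on $F$,
\begin{align}
\Psi_\alpha+Z&\ge N+3\alpha_0^{-1/2}|M_\alpha-\beta|&&\text{if }\alpha_0\le\alpha\le\alpha_1,\label{eq:mid}\\
\Psi_{\alpha_1}+Z&\ge N+\tfrac52\alpha_1^{-1/2}(M_{\alpha_1}-\beta)&&\text{if }\alpha>\alpha_1.\label{eq:edge}
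\end{align}
\end{lemma}

\section{Analyzing Our Estimator}

We measure the distance from the Gaussian case by
\[
\kappa=n\Exp\,\omega(y),\qquad\text{where }\omega(y)=\min(y^2,y^4).
\]
Since $2\tau^2y^2-\tau^4\le\omega(y)\le y^2$ when $\tau^2\le\frac12$, we have
\begin{equation}\label{eq:kappa}
N^2/n\le\kappa\le N.
\end{equation}
The lower bound lets $\kappa$ absorb the effects of finite $n$. Theorem~\ref{thm:main} follows from three estimates, which are proved in Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:chernoff}
For $0\le s\le1$, we have $\Pr(F,\ |\alpha-\frac16|\ge s)\le CN\exp(-\frac N2-c\kappa-cNs^2)$.
\end{lemma}

\begin{lemma}\label{lem:scale}
$\Pr(F,\ |\alpha-\frac16|\ge N^{-1/5})\le\kappa N^{-2}\,\Pb(z)$.
\end{lemma}

\begin{lemma}\label{lem:local}
If $\kappa\le\log^2N$, then $\Pr(F,\ |\alpha-\frac16|<N^{-1/5})\le e^{-c\kappa}\,\Pb(z)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
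We show that $\Pr(F)+\delta/n\le\Pb(z)$. Recall that $\Pb(z)\asymp e^{-N/2}/z$.

If $\kappa>\log^2N$, Lemma~\ref{lem:chernoff} with $s=0$ gives $\Pr(F)\le\Pb(z)/2$, and $\delta/n\le\Pb(z)/2$ as well. If $\kappa\le\log^2N$, then~\eqref{eq:kappa} gives $\delta/n\le2\kappa N^{-2}\Pb(z)$. Lemmas~\ref{lem:scale} and~\ref{lem:local} then yield
\[
\Pr(F)+\delta/n\le\big(e^{-c\kappa}+3\kappa N^{-2}\big)\Pb(z).
\]
For large $N$, the factor in parentheses is at most 1 throughout $0\le\kappa\le\log^2N$. Adding the negative tail gives failure probability at most $2\Pb(z)=\delta$. The limit of $\sqrt n\,\eps^*$ follows from Proposition~\ref{prop:lower}(a).
\end{proof}

\section{Proofs of Lemmas~\ref{lem:chernoff}, \ref{lem:scale} and~\ref{lem:local}}\label{sec:proofs}

\subsection{A Chernoff Bound with Slack}

For $1\le a<\sqrt{12}$, let $k_a=3a^2/(12-a^2)$ and
\[
q_a(u)=1+au+k_au^2,\qquad G_a(u)=a\psi_1(u)+(a^2/2-3)\chi_1(u).
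\]
The inequality $e^{G_a}\le q_a$ and the factorization~\eqref{eq:factor} are from~\cite{LV}. We need a lower bound on the difference, so we give a full proof.

\begin{lemma}\label{lem:quad}
Uniformly for $a$ in a compact subset of $[1,\sqrt{12})$ and $u\in\mathbb R$,
\[
q_a(u)-e^{G_a(u)}\ge c\big(\omega(u)+(a^2-6)^2u^2\big),
\]
where $c>0$ depends only on the subset.
\end{lemma}

\begin{proof}
The minimum of $q_a$ is $a^2/12$, attained at $u=-(12-a^2)/(6a)$. Let $f=\log q_a-G_a$ and $r=(6-a^2)/(3a)$. Expanding both sides shows that, for $|u|<1$,
\begin{equation}\label{eq:factor}
f'(u)=\frac{3ak_a\,u\,(u+2/a)\,(u+r)^2}{q_a(u)}.
\end{equation}
For $|u|\le\frac12$ the factor $u+2/a$ is bounded below by a positive constant. So
\[
f(u)\ge c\int_0^us(s+r)^2\,ds=cu^2\Big(\frac{u^2}4+\frac{2ur}3+\frac{r^2}2\Big)\ge c\,u^2(u^2+r^2),
\]
which gives the claim in this range. Since $G_a$ is bounded and $q_a$ grows quadratically, compactness reduces the rest to showing that $f(u)>0$ for all $u\neq0$.

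For $u>0$, the function $f$ is increasing. On $[-1,0)$, \eqref{eq:factor} gives $f>0$ when $a\le2$, and for $a>2$ it reduces the claim to $f(-1)>0$. Put $s=a^2/2-3\in(-1,3)$. Using $a\le(a^2+6.25)/5$,
\[
q_a(-1)=\frac{18}{3-s}-2-a\ge1.55+1.6s+\frac{2s^2}{3-s}.
\]
We also have $e^s\le1+s+\frac{3s^2}{2(3-s)}$, because $\frac32s^2-(3-s)(e^s-1-s)$ is convex with a double zero at 0. Therefore $q_a(-1)-e^s\ge0.55+0.6s+s^2/8>0$.

For $u<-1$, $G_a$ equals the constant $a^2/2-3$. If $a\ge\sqrt3$, the minimum of $q_a$ lies to the right of $-1$, so $f(u)>f(-1)>0$. If $a\le\sqrt3$, then $a^2/12>e^{a^2/2-3}$, because the concave function $\log t-6t+3$ is positive at $t=\frac1{12}$ and at $t=\frac14$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chernoff}]
Suppose first that $\alpha<\alpha_0$. Then $M^b_{\alpha_0}\ge\beta$, so $M_{\alpha_0}\ge N/20$ by~\eqref{eq:sqrt}. This is a sum of independent $[0,1]$-valued terms with total mean at most $\alpha_0N$. The probability is therefore at most $(20e\alpha_0)^{N/20}\le e^{-2N}$, which suffices since $\kappa\le N$.

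Now let $\alpha\ge\alpha_0$, so that $|Z|\le C$. Take a grid in $[\alpha_0,\alpha_1]$ with $O(N)$ points and spacing at most $1/N$, containing both endpoints. Let $v$ be the largest grid point not exceeding $\alpha$, and define $a\ge1$ by $\sqrt v=(12-a^2)/(6a)$. The values $v=\frac16$ and $v=\alpha_1$ correspond to $a=\sqrt6$ and $a=1$. We claim that on $F$,
\begin{equation}\label{eq:threshold}
\sum_iG_a(\sqrt v\,y_i)=a\sqrt v\,\Psi_v+\Big(\frac{a^2}2-3\Big)M_v\ge\Big(\frac32-\frac{a^2}{12}\Big)N-C.
\end{equation}
If $\alpha>\alpha_1$, this is~\eqref{eq:edge}. Otherwise $M_\alpha\le CN$ by~\eqref{eq:sqrt}, so replacing $\alpha$ by $v$ changes $M_\alpha$ and $\Psi_\alpha$ by $O(M_\alpha/N)=O(1)$. Then~\eqref{eq:threshold} follows from~\eqref{eq:mid}, since $|a^2/2-3|\le3$ and $\beta=N/6-1/6$.

For a fixed grid point $v$, Lemma~\ref{lem:quad} gives
\[
n\log\Exp e^{G_a(\sqrt v y)}\le n\Exp\big(e^{G_a(\sqrt vy)}-1\big)\le\Big(1-\frac{a^2}{12}\Big)N-c\kappa-cN\Big(v-\frac16\Big)^2.
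\]
By Markov's inequality, \eqref{eq:threshold} has probability at most $C\exp(-N/2-c\kappa-cN(v-\frac16)^2)$. Sum over the grid points with $|v-\frac16|\ge s-1/N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
If $\kappa\ge e^{-\sqrt N}$, apply Lemma~\ref{lem:chernoff} with $s=N^{-1/5}$.

Otherwise $n\ge N^2e^{\sqrt N}$ by~\eqref{eq:kappa}, and so $\gamma\le N^{-2}$. Let $v_\pm=\frac16\pm N^{-1/5}$. By~\eqref{eq:sqrt}, on $\mathcal P$ the event $\alpha\ge v_+$ implies $M_{v_+}\le\beta+C$, and the event $\alpha\le v_-$ implies $M_{v_-}\ge\beta-C$. Each $M_{v_\pm}$ has mean $v_\pm N+O(\kappa)$ and variance $O(\kappa)$. So either event requires a deviation of at least $t=N^{4/5}/2$. By Bennett's inequality, their total probability is at most
\[
2(C\kappa/t)^t\le2\kappa e^{-\sqrt N(t-1)}\le\kappa N^{-2}\Pb(z).\qedhere
\]
\end{proof}

\subsection{Removing the Dependence on $\alpha$}

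For the rest of this section, assume $\kappa\le\log^2N$. The Taylor series of $1+y+y^2/2-e^{y-y^3/6}$ begins with $y^4/8$. Fix an absolute constant $\eta\in(0,1]$ such that this function is at least $0.12y^4$ on $[-\eta,\eta]$. Define
\[
T=n\Exp\big[y^3\one_{|y|\le\eta}\big],\qquad\theta=\frac TN,\qquad\alpha_*=\frac\beta N(1-\theta),\qquad\lambda=1-\frac\theta3.
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:theta}
N\theta^2\le n\Exp\big[y^4\one_{|y|\le\eta}\big]\le\kappa.
\end{equation}
Let $g(y)=\psi_{\alpha_*}(y)+N^{-1/10}\min(y^4,1)$, and put
\[
S=\sum_ig(y_i),\qquad\Lambda=M_{\alpha_*}-\beta,\qquad\Delta=\min\big(N^{-4/5}\Lambda^2,\,3|\Lambda|\big).
\]
Finally write $\cl(s)=\max(-2,\min(s,3))$.

\begin{lemma}\label{lem:linear}
The event $F\cap\{|\alpha-\frac16|<N^{-1/5}\}$ is contained in $E=\{S+\cl(hW)+\Delta\ge N\}$.
\end{lemma}

\begin{proof}
Both $\alpha$ and $\alpha_*$ lie in $[\frac19,\frac14]$, so $Z\le\cl(hW)$. Put $d=|\alpha-\alpha_*|\le2N^{-1/5}$, $\varrho=|M_\alpha-\beta|$ and $Q=\sum_i\min(y_i^4,1)$.

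The differences $\chi_\alpha(y_i)-\chi_{\alpha_*}(y_i)$ all have the same sign, so their absolute values sum to at most $|\Lambda|+\varrho$. Each is at most $dy_i^2$ in absolute value, with equality if $|y_i|\le2$, and each vanishes if $|y_i|>3$. Also $\sum_{|y_i|\le3}y_i^2\le9M_\alpha\le CN$. Thus, by Cauchy--Schwarz,
\begin{equation}\label{eq:two}
|\Psi_\alpha-\Psi_{\alpha_*}|\le\min\big(3|\Lambda|+3\varrho,\ Cd\sqrt{NQ}\big).
\end{equation}
The terms with $|y_i|\le2$ give $|\Lambda|+\varrho\ge d(M_\alpha-Q)\ge d(\beta-\varrho-Q)$. Multiplying by $d$ and using $d|\Lambda|\le d^2\beta/2+\Lambda^2/(2\beta)$, we get $d^2N\le C(\Lambda^2/N+d\varrho+d^2Q)$. Hence, for large $N$,
\[
Cd\sqrt{NQ}\le\tfrac12N^{-1/10}Q+CN^{1/10}\,d^2N\le N^{-1/10}Q+N^{-4/5}\Lambda^2+\varrho .
\]
With~\eqref{eq:two}, this gives $\Psi_\alpha\le S+\Delta+3\varrho$. Now apply~\eqref{eq:mid}.
\end{proof}

\subsection{The Tilted Distribution}

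Let $\mathcal M=\Exp e^{\lambda g(y)}$. Under $\tP$, the samples are i.i.d.\ with density $e^{\lambda g}/\mathcal M$ relative to their original law. This density lies between two positive absolute constants, since $g$ is bounded.

\begin{lemma}\label{lem:tilt}
We have $\mathcal M^ne^{-\lambda N}\le\exp(-\frac N2+\frac\theta6-c\kappa)$. Writing $\bar g=g(y)-\tE g(y)$,
\[
n\tE g=N+\tfrac\theta6+O(\kappa),\quad n\tE\bar g^2=N+T+O(\kappa),\quad n\tE\bar g^3=T+O(\kappa),\quad n\tE\bar g^4=O(\kappa).
\]
Also $n\tE\chi_{\alpha_*}=\beta+O(\kappa)$ and $n\tE\chi_{\alpha_*}^2=O(\kappa)$.
\end{lemma}

\begin{proof}
Suppose $f$ is bounded and $f(y)=f_1y+f_2y^2+f_3y^3+O(y^4)$ on $[-\eta,\eta]$, with bounded coefficients. Then $n\Exp f=f_2N+f_3T+O(\kappa)$. This gives $\mathcal M=1+O(N/n)$, and
\begin{align*}
n\Exp ge^{\lambda g}&=\lambda N+(\lambda^2/2-\alpha_*)T+O(\kappa),& n\Exp g^2e^{\lambda g}&=N+\lambda T+O(\kappa),\\
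n\Exp\chi_{\alpha_*}e^{\lambda g}&=\alpha_*(N+\lambda T)+O(\kappa),& n\Exp g^3e^{\lambda g}&=T+O(\kappa).
\end{align*}
Both $g^4$ and $\chi_{\alpha_*}^2$ are $O(\omega)$. Dividing by $\mathcal M$ and centering change these quantities by $O(N^2/n)=O(\kappa)$. The moment claims follow on substituting $\lambda$ and $\alpha_*$, since $\theta T\le\kappa$.

For the first claim, define
\[
\sigma_{t,v}(y)=1+ty+\frac{t^2y^2}2+t\Big(\frac{t^2}6-v\Big)y^3\one_{|y|\le\eta}-e^{t\psi_v(y)}.
\]
Near $(t,v)=(1,\frac16)$, this is Lipschitz in $(t,v)$ with constant $O(\omega(y))$. Also $e^{\lambda g}\le e^{\lambda\psi_{\alpha_*}}+CN^{-1/10}\omega$. So with $\Sigma=n\Exp\sigma_{1,1/6}$,
\[
n\log\mathcal M-\lambda N\le\Big(\frac{\lambda^2}2-\lambda\Big)N+\lambda\Big(\frac{\lambda^2}6-\alpha_*\Big)T-\Sigma+o(\kappa).
\]
The first term equals $-N/2+N\theta^2/18$. Since $\lambda^2/6-\alpha_*=\frac1{6N}+\frac\theta{18}+O(\theta^2+|\theta|/N)$, the second equals $\theta/6+N\theta^2/18+o(\kappa)$. The total is
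\[
-\frac N2+\frac\theta6+\frac{N\theta^2}9-\Sigma+o(\kappa).
\]
Lemma~\ref{lem:quad} with $a=\sqrt6$ and $u=y/\sqrt6$ gives $\sigma_{1,1/6}\ge c\omega$, so $\Sigma\ge c\kappa$. The choice of $\eta$ and~\eqref{eq:theta} give $\Sigma\ge0.12N\theta^2$. As $\frac19<0.12$, the claim follows.
\end{proof}

\subsection{The Size of the Dither}

The next lemma says that the dither is large enough to hide any lattice structure, and small enough to be affordable.

\begin{lemma}\label{lem:dither}
There is a deterministic number $\ell$ with $0<\ell\le C\sqrt{\kappa/N}$ such that:
\begin{enumerate}
\item[(i)] $\tP(h<\ell)+\tP(\text{the tail is constant})\le C\kappa/N^2$;
\item[(ii)] $\tE\min(h^2,1)\le C\kappa/N$;
\item[(iii)] $|\tE e^{i\xi g(y)}|\le\exp(-cN\xi^2/n)$ for $|\xi|\le2/\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma=|y-y'|$ for independent $y,y'$, and let $\Gamma_\circ=\min(\Gamma,1)$. The bounds on the tilted density give
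\[
m\tE\Gamma_\circ^4\le m\tE\omega(\Gamma)\le C\kappa,\qquad V:=m\tE\Gamma_\circ^2\ge cm\Exp\big(\Gamma^2-\omega(\Gamma)\big)\ge cN.
\]
Let $\ell$ be the least number with $m\tE[\Gamma_\circ^2\one_{\Gamma_\circ\le\ell}]\ge V/4$. Then $\ell>0$ and $m\tE[\Gamma_\circ^2\one_{\Gamma_\circ\ge\ell}]\ge3V/4$. Hence $\ell^2\le C\kappa/N=o(1)$.

Let $\Gamma_j=|y_{2j}-y_{2j-1}|$ and $U=\sum_{j\le m}\min(\Gamma_j^2,1)(\one_{\Gamma_j\ge\ell}-\one_{\Gamma_j<\ell})$. Its mean is at least $V/2$ and its variance is at most $C\kappa$. So $U>V/4$ except with probability $C\kappa/N^2$. On that event the gaps below $\ell$ carry less than half of $\sum_j\Gamma_j^2$, so $h\ge\ell$, and the head is not constant. The tail is longer than the head, so it is no more likely to be constant. This proves (i).

The gaps of size at least $h$ carry at least half of $\sum_j\Gamma_j^2$. Therefore
\[
\tfrac12\min(h^2,1)\sum_j\Gamma_j^2\le\sum_j\omega(\Gamma_j).
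\]
Since $\sum_j\Gamma_j^2\ge U$, taking expectations on the event $U>V/4$ proves (ii).

For (iii), use $1-|\tE e^{i\xi g}|^2=\tE[1-\cos\xi(g(y)-g(y'))]$, and keep only the pairs with $\Gamma\le\ell$ and $|y|\le\frac1{10}$. For these pairs $\frac12\Gamma\le|g(y)-g(y')|\le\frac54\Gamma$. The argument of the cosine is then at most $\frac52<\pi$ in absolute value, so the integrand is at least $c\xi^2\Gamma^2$. The restriction on $y$ removes only $O(\ell^2\kappa)=o(N)$ from $m\tE[\Gamma^2\one_{\Gamma\le\ell}]\ge V/4$. Thus $1-|\tE e^{i\xi g}|^2\ge cN\xi^2/n$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:local}}

By Lemma~\ref{lem:linear}, it suffices to bound
\[
\Pr(E)=\mathcal M^ne^{-\lambda N}J,\qquad\text{where }J=\tE\big[e^{-\lambda(S-N)}\one_E\big].
\]
Let $J_0=e^{N/2}\Pb(z)\asymp1/z$, and call a quantity \emph{negligible} if it is $o(\kappa/z)$. We will prove that
\begin{equation}\label{eq:J}
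J\le(1-\theta/6)J_0+o(\kappa/z).
\end{equation}
Then $J\le J_0e^{-\theta/6+o(\kappa)}$, and Lemma~\ref{lem:tilt} gives $\Pr(E)\le e^{-c\kappa}\Pb(z)$, as required.

\paragraph{Step 1: large remainders.}
Under $\tP$, $\Lambda$ is a sum of bounded independent terms, with total mean and variance $O(\kappa)$. So $\tE e^{\pm7\Lambda}\le e^{C\kappa}$. On $E$, the weight $e^{-\lambda(S-N)}$ is at most $Ce^{6|\Lambda|}$. Since $\Delta>1$ forces $|\Lambda|>N^{2/5}$, that event contributes at most
\[
Ce^{-N^{2/5}}\,\tE[\cosh(7\Lambda)-1]\le Ce^{-N^{2/5}}\kappa e^{C\kappa}
\]
to $J$, which is negligible. From now on we restrict to $\Delta\le1$ and $S\ge N-4$. There the weight is bounded, so we may discard any event of negligible probability.

\paragraph{Step 2: an independent dither.}
The variables $S$, $h$ and $\Delta$ are $\mathcal G$-measurable, and $E$ is monotone in $W$. By~\eqref{eq:rank}, replacing $W$ by an independent $W^*$ costs at most $C\tE[1/R_0]$. This is $O(\kappa/N^2)$ by~\eqref{eq:kappa} and Lemma~\ref{lem:dither}(i).

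Put $\bar h=\max(h,\ell)$ and $Z^*=\bar hW^*$. By Lemma~\ref{lem:dither} and Chebyshev's inequality, the events $h<\ell$ and $|Z^*|>1$ have probability $O(\kappa/N)$, and we discard them. What remains of $E$ is covered by
\[
E_1=\{S+Z^*\ge N,\ |Z^*|\le1\}\qquad\text{and}\qquad E_2=\{N-N^{-4/5}\Lambda^2\le S+Z^*<N\}.
\]

\paragraph{Step 3: $E_2$ is negligible.}
Let $I_1$ index the head, and split the tail into blocks $I_2,I_3$ of size at least $n/4$ each. Write $\Lambda_j=\sum_{i\in I_j}(\chi_{\alpha_*}(y_i)-\beta/n)$. Then $\Lambda^2\le9\max_j\Lambda_j^2$, and $\tE\Lambda_j^2\le C(\kappa+\kappa^2)$.

For each $j$, choose $j'\in\{2,3\}$ with $j'\ne j$, and condition on the samples outside $I_{j'}$. This fixes $\Lambda_j$ and $\bar h$. The conditional characteristic function of $S+Z^*$ vanishes for $|\xi|>1/\ell$. Elsewhere its modulus is at most $e^{-cN\xi^2}$, by Lemma~\ref{lem:dither}(iii). So $S+Z^*$ has conditional density at most $C/z$, and
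\[
\tP(E_2)\le\frac Cz\,N^{-4/5}\sum_j\tE\Lambda_j^2=o(\kappa/z).
\]

\paragraph{Step 4: Fourier inversion.}
Fix a smooth even function $\pi_0$ with $\one_{[-1,1]}\le\pi_0\le\one_{[-2,2]}$. The contribution of $E_1$ to $J$ is at most
\[
J_1=\tE\Big[e^{-\lambda(S+Z^*-N)}\one_{S+Z^*\ge N}\;e^{\lambda Z^*}\pi_0(Z^*)\Big].
\]
Let $K(\xi)=\tE[e^{(\lambda+i\xi)Z^*}\pi_0(Z^*)\mid\bar h]$. The function $v\mapsto e^{(\lambda+i\xi)v}\pi_0(v)$ is bounded, and its second derivative is $O(1+\xi^2)$. Since $W^*$ is centered with finite variance,
\begin{equation}\label{eq:Klow}
|K(\xi)-1|\le C(1+\xi^2)\min(\bar h^2,1).
\end{equation}
Next write $e^{\lambda v}\pi_0(v)=\int e^{itv}p_0(t)\,dt$, where $|p_0(t)|\le C(1+|t|)^{-3}$. Then $K(\xi)$ is the integral of $p_0(t)$ against the characteristic function of $W^*$ at $\bar h(\xi+t)$. Only $|\xi+t|\le1/\ell$ contributes, so
\begin{equation}\label{eq:Khigh}
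|K(\xi)|\le C\xi^{-2}\qquad\text{for }|\xi|\ge2/\ell.
\end{equation}
This decay justifies Fourier inversion, which gives
\[
J_1=\frac1{2\pi}\int_{\mathbb R}\frac{\tE[e^{i\xi(S-N)}K(\xi)]}{\lambda+i\xi}\,d\xi .
\]
By~\eqref{eq:Khigh}, the range $|\xi|\ge2/\ell$ contributes $O(\ell^2)=O(\kappa/N)$. In the remaining range, $K$ depends only on the head, while the tail supplies an independent factor of modulus at most $e^{-cN\xi^2}$. By~\eqref{eq:Klow} and Lemma~\ref{lem:dither}(ii), replacing $K$ by 1 there costs $O(\kappa/N)$.

Let $\xi_0=c_0\sqrt{N/\kappa}$, where $c_0$ is a small absolute constant, so that $\xi_0\le2/\ell$. The range $\xi_0\le|\xi|\le2/\ell$ contributes $O(e^{-cN^2/\kappa})=O(\kappa/N^2)$. With $\varphi(\xi)=\tE e^{i\xi(S-N)}$, we are left with
\begin{equation}\label{eq:central}
J_1=\frac1{2\pi}\int_{-\xi_0}^{\xi_0}\frac{\varphi(\xi)}{\lambda+i\xi}\,d\xi+O(\kappa/N).
\end{equation}

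\paragraph{Step 5: the first-order term.}
Write $s=i\xi$ and $p(s)=s/6+Ns^2/2+Ns^3/6$. For $|\xi|\le\xi_0$ we have $N\xi^2/n\le c_0^2$ by~\eqref{eq:kappa}, so we may expand the logarithm of $\tE e^{i\xi\bar g}$. The moments in Lemma~\ref{lem:tilt} give
\[
\log\varphi(\xi)=\frac{Ns^2}2+\theta p(s)+O\big(\kappa(|\xi|+\xi^4)\big).
\]
The error from linearizing the logarithm is $O(N^2\xi^4/n)$, and is included. By~\eqref{eq:theta} and the choice of $\xi_0$, the last two terms have total modulus at most $N\xi^2/4+1$. Hence
\[
\big|\varphi(\xi)-e^{Ns^2/2}(1+\theta p(s))\big|\le Ce^{-N\xi^2/4}\big(\theta^2|p(s)|^2+\kappa(|\xi|+\xi^4)\big).
\]
The right side integrates to $O(\kappa/N)$. We also have $\frac1{\lambda+s}=\frac1{1+s}+\frac{\theta}{3(1+s)^2}+O(\theta^2)$. Substitute these in~\eqref{eq:central} and extend the integral to $\mathbb R$, at a further cost of $O(\kappa/N)$:
\[
J_1=\frac1{2\pi}\int_{\mathbb R}e^{Ns^2/2}\Big[\frac1{1+s}+\theta\Big(\frac{p(s)}{1+s}+\frac1{3(1+s)^2}\Big)\Big]d\xi+O(\kappa/N).
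\]
The first term equals $\Exp[e^{-X}\one_{X\ge0}]$ for $X\sim\mathcal N(0,N)$, which is $J_0$. In the second, integration by parts replaces $(1+s)^{-2}$ by $Ns/(1+s)$. Now
\[
\frac{\frac16+p(s)+\frac13Ns}{1+s}=\frac{1+Ns^2+2Ns}6,
\]
and this integrates to zero against $e^{-N\xi^2/2}$. So the coefficient of $\theta$ is exactly $-J_0/6$, which proves~\eqref{eq:J}.\qed

\section{All Sample Sizes, and Lower Bounds}

\subsection{Proof of Theorem~\ref{thm:all}}

We may assume $(1+\eps^2)^{n/2}>e$, since otherwise the bound is trivial. Put $\rho=\eps/\sqrt{1+\eps^2}$ and $r=n\rho^2/(1+n\rho^2)$. Let $e_k$ be the $k$-th elementary symmetric polynomial. For $\mu'\in\mathbb R$ and $\sigma'>0$, define
\[
B(\mu',\sigma')=\sum_{k=0}^n\frac{r^k}{\binom nk}\,e_k\Big(\frac{x_1-\mu'}{\sigma'},\dots,\frac{x_n-\mu'}{\sigma'}\Big)^2 .
\]

\begin{estimator}\label{est:all}
Call $(\mu',\sigma')$ \emph{plausible} if $eB(\mu',\sigma')<(1+\eps^2)^{n/2}$. Output the supremum of $\mu'-\eps\sigma'$ over all plausible pairs.
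\end{estimator}

Plausible pairs exist, since $B\to1$ as $\sigma'\to\infty$. The output is lower semicontinuous in the data, and hence measurable. We make no claim about its running time.

\begin{lemma}\label{lem:pair}
Any two plausible pairs satisfy $\mu_2-\eps\sigma_2<\mu_1+\eps\sigma_1$.
\end{lemma}

\begin{proof}
Suppose instead that $\mu_2-\mu_1\ge\eps s$, where $s=\sigma_1+\sigma_2$. Put $t=\sqrt{\sigma_1\sigma_2}/\rho$ and
\[
w_1=\mu_1-\sigma_1/\eps+it,\qquad w_2=\mu_2+\sigma_2/\eps+it,\qquad A_j^2=\sigma_j^2+|w_j-\mu_j|^2=\sigma_js/\rho^2 .
\]
For real $x$, the area of the triangle with vertices $x,w_1,w_2$ shows that $|x-w_1||x-w_2|\ge t|w_2-w_1|\ge t\eps s/\rho^2$. So the quadratics $Q_j(x)=|x-w_j|^2/A_j^2$ satisfy
\[
Q_1(x)Q_2(x)\ge\eps^2/\rho^2=1+\eps^2.
\]
Hence $\prod_iQ_j(x_i)\ge(1+\eps^2)^{n/2}$ for at least one $j$.

For that $j$, let $u_i=(x_i-\mu_j)/\sigma_j$ and $\zeta=\sigma_j/(\mu_j-w_j)$. Then $Q_j(x_i)=|1+\zeta u_i|^2/(1+|\zeta|^2)$, and $|\zeta|^2/(1+|\zeta|^2)=\sigma_j^2/A_j^2\le\rho^2$. By Cauchy--Schwarz,
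\[
\prod_iQ_j(x_i)=\frac{|\sum_k\zeta^ke_k(u)|^2}{(1+|\zeta|^2)^n}\le B(\mu_j,\sigma_j)\Big(\frac{1+|\zeta|^2/r}{1+|\zeta|^2}\Big)^n\le B(\mu_j,\sigma_j)\Big(1+\frac1n\Big)^n.
\]
This contradicts plausibility.
\end{proof}

By the lemma, $|\muhat-\mu'|\le\eps\sigma'$ for every plausible pair. If $\sigma=0$, then $(\mu,\sigma')$ is plausible for all $\sigma'>0$, so $\muhat=\mu$. If $\sigma>0$, distinct square-free monomials in the standardized samples are orthonormal, so $\Exp e_k^2=\binom nk$. Thus $\Exp B(\mu,\sigma)\le1/(1-r)=1+n\rho^2$, and Markov's inequality gives the first claim of the theorem.

For the second claim, choose $\eps$ so that $t:=n\log(1+\eps^2)=2\log(8(L+3)/\delta)$. Then $n\rho^2\le t$. Using $\log(L+3)\le\log3+L/3$, we get $e(1+t)\le8(L+3)$. So the failure probability is at most $\delta$.\qed

\subsection{Lower Bounds and Proof of Theorem~\ref{thm:minimax}}

The following bounds use standard constructions; compare~\cite{Catoni,DLLO,DM}.

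\begin{proposition}\label{prop:lower}
If a possibly randomized estimator is $(\eps,\delta)$-accurate, then
\[
\text{(a) }\ \eps\ge\frac z{\sqrt n},\qquad\text{(b) }\ \delta\ge\frac{(1+\eps^2)^{-(n+1)/2}}{\sqrt{8(n+1)}},\qquad\text{(c) }\ \eps^2\ge\delta^{-1/n}-1\ge\frac Ln.
\]
Parts (a) and (b) hold even if $\sigma$ is known.
\end{proposition}

\begin{proof}
(a) Take $D=\mathcal N(\mu,1)$ with $\mu\sim\mathcal N(0,t^2)$. The posterior is normal with variance $1/(n+t^{-2})$. So $\delta\ge2\Pb(\eps\sqrt{n+t^{-2}})$, and we let $t\to\infty$.

(b) Let $n'\in\{n,n+1\}$ be even, and give the estimator $n'$ samples. For $\eps'>\eps$, take the two distributions on $\{\pm1\}$ with means $\pm\eps'/\sqrt{1+\eps'^2}$. They have the same variance, and no output is accurate for both. Each sequence with equally many $+1$'s and $-1$'s is equally likely under the two. Therefore
\[
2\delta\ge\binom{n'}{n'/2}2^{-n'}(1+\eps'^2)^{-n'/2}\ge(2n')^{-1/2}(1+\eps'^2)^{-n'/2}.
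\]
Let $\eps'\downarrow\eps$.

(c) Put mass $p$ at $t$ and mass $1-p$ at 0, where $p/(1-p)>\eps^2$. Then $\mu-\eps\sigma$ is a positive multiple of $t$. As $t\to\infty$, the probability that the output on the all-zero sample is accurate tends to 0. So $\delta\ge(1-p)^n$. Let $p/(1-p)\downarrow\eps^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimax}]
If $L\le\sqrt{n\log n}$, then $\sqrt{e^{z^2/n}-1}=(1+O(L/n))z/\sqrt n$. The claim follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}(a).

If $\sqrt{n\log n}\le L\le n^{3/2}$, then $z^2=2L+O(\log n)$. Theorem~\ref{thm:all} and Proposition~\ref{prop:lower}(b) give
\[
\log\big(1+(\eps^*)^2\big)=\frac{z^2}n+O\Big(\frac{\log n}n+\frac L{n^2}\Big).
\]
The derivative of $u\mapsto\log\sqrt{e^u-1}$ is at most $1+1/u$, and here $u\asymp L/n$. So the relative error in $\eps^*$ is
\[
O\Big(\Big(1+\frac nL\Big)\Big(\frac{\log n}n+\frac L{n^2}\Big)\Big)=O\Big(\sqrt{\frac{\log n}n}\Big).\qedhere
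\]
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AMS} N. Alon, Y. Matias and M. Szegedy. The space complexity of approximating the frequency moments. \emph{J. Comput. System Sci.} 58, 1999.
\bibitem{BBEM} B. Beauzamy, E. Bombieri, P. Enflo and H. Montgomery. Products of polynomials in many variables. \emph{J. Number Theory} 36, 1990.
\bibitem{CLX} Z. Cai, X. Li and L. Xu. Berry--Esseen bounds and moderate deviations for Catoni-type robust estimation. arXiv:2602.12589, 2026.
\bibitem{Catoni} O. Catoni. Challenging the empirical mean and empirical variance: a deviation study. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48, 2012.
\bibitem{CS} L. H. Y. Chen and Q.-M. Shao. Normal approximation for nonlinear statistics using a concentration inequality approach. \emph{Bernoulli} 13, 2007.
\bibitem{DM} R. Degenne and T. Mathieu. Information lower bounds for robust mean estimation. arXiv:2403.01892, 2024.
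\bibitem{DLLO} L. Devroye, M. Lerasle, G. Lugosi and R. I. Oliveira. Sub-Gaussian mean estimators. \emph{Ann. Statist.} 44, 2016.
\bibitem{GHP} S. Gupta, S. B. Hopkins and E. Price. Beyond Catoni: sharper rates for heavy-tailed and robust mean estimation. \emph{COLT}, 2024.
\bibitem{JVV} M. Jerrum, L. Valiant and V. Vazirani. Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43, 1986.
\bibitem{LV} J. C. H. Lee and P. Valiant. Optimal sub-Gaussian mean estimation in $\mathbb R$. \emph{FOCS}, 2021. arXiv:2011.08384.
\bibitem{LVhigh} J. C. H. Lee and P. Valiant. Optimal sub-Gaussian mean estimation in very high dimensions. \emph{ITCS}, 2022.
\bibitem{Minsker} S. Minsker. U-statistics of growing order and sub-Gaussian mean estimators with sharp constants. arXiv:2202.11842, 2022.
\bibitem{NY} A. Nemirovsky and D. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
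\bibitem{Nishiyama} T. Nishiyama. A tight lower bound for the Hellinger distance with given means and variances. Preprint, 2020.
\bibitem{OOR} R. I. Oliveira, P. Orenstein and Z. F. Rico. Finite-sample properties of the trimmed mean. arXiv:2501.03694, 2025.
\bibitem{vPZ} B. P. G. van Parys and B. Zwart. Optimal estimators for heavy-tailed mean estimation via convex analysis. arXiv:2606.27899, 2026.
\bibitem{Petrov} V. V. Petrov. \emph{Sums of Independent Random Variables}. Springer, 1975.
\bibitem{Rubtsov} B. Rubtsov. Unknown-scale sharp mean estimation under finite covariance. arXiv:2612.09049, 2026.
\bibitem{Stevens} W. L. Stevens. Fiducial limits of the parameter of a discontinuous distribution. \emph{Biometrika} 37, 1950.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lem:center}}\label{app}

On $\mathcal P$ we have $|b|\le C\gamma$ and $nb^2\le C\gamma N$. The function $\sqrt{\chi_v}$ is $\sqrt v$-Lipschitz, so~\eqref{eq:sqrt} follows from the triangle inequality in $\mathbb R^n$.

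Let $v\in[\alpha_0,\alpha_1]$. Almost everywhere, $|\psi_v'-1|\le3\chi_v$ and $|\chi_v'-2v\psi_v|\le C\chi_v$. Also $\psi_v$ is 2-Lipschitz, and $\chi_v(w+t)\le2\chi_v(w)+2vt^2$. Integrating from $w$ to $w+b$ gives
\begin{align*}
|\psi_v(w+b)-\psi_v(w)-b|&\le C\big(|b|\chi_v(w)+b^2\big),\\
|\chi_v(w+b)-\chi_v(w)-2vb\psi_v(w)|&\le C\big(|b|\chi_v(w)+b^2\big).
\end{align*}
Take $v=\min(\alpha,\alpha_1)$, so that $M_v^b\le\beta$, and sum over $w=y_i-b$. We obtain
\begin{equation}\label{eq:recenter}
|\Psi_v-\Psi^b_v|\le C\gamma N,\qquad|M_v-M_v^b|\le C\gamma\big(N+|\Psi_v^b|\big).
\end{equation}

Next we claim that $\Psi^b_\alpha\le\Psi^b_v+\alpha_1^{-1/2}(\beta-M_v^b)$. For $\alpha\le\alpha_1$ this is an equality. For $\alpha>\alpha_1$, raising the parameter from $\alpha_1$ to $\alpha$ discards at most $\beta-M_v^b$ further weight. All of it comes from points with $|y_i-b|\le\alpha_1^{-1/2}$, which proves the claim. Hence on $F$,
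\[
\varrho:=\Psi_v^b+\alpha_1^{-1/2}(\beta-M_v^b)+Z-N>C_1\gamma N.
\]
Since $|Z|\le\alpha_0^{-1/2}$, we have $|\Psi_v^b|\le\varrho+CN$. So both errors in~\eqref{eq:recenter} are at most $C(C_1^{-1}+\gamma)\varrho$. This is as small a multiple of $\varrho$ as we wish, once $C_1$ is large and $\gamma$ is small.

If $\alpha\le\alpha_1$, then $M_v^b=\beta$, and~\eqref{eq:mid} follows. If $\alpha>\alpha_1$, then $\beta-M_v^b\ge0$, so
\[
\Psi_v^b+\tfrac52\alpha_1^{-1/2}(\beta-M_v^b)+Z-N\ge\varrho,
\]
and~\eqref{eq:edge} follows.\qed

\end{document}
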